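\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\Re{\operatorname{Re}}
\def\Ad{\operatorname{Ad}}
\def\Ind{\operatorname{Ind}}
\def\Hom{\operatorname{Hom}}
\def\Sym{\operatorname{Sym}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\X{\mathfrak{X}}
\def\fS{\mathfrak{S}}
\def\<{\langle}
\def\>{\rangle}

\title{On Levi periods of cusp forms and endoscopy for $\SO_{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

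\begin{document}

\begin{abstract}
We evaluate the period of a cusp form on the split group $\SO_{2n+1}$ over the Siegel Levi subgroup $\GL_n$, twisted by a Hecke character. It is a finite sum of Euler products indexed by the summands of degree $2\lceil n/2\rceil$ of the functorial lift to $\GL_{2n}$. The period is non-zero on a cuspidal representation exactly when the representation is generic and one of these summands has a non-zero twisted central $L$-value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Integrating a cusp form over a subgroup often produces a special value of an $L$-function, and the first instance of this goes back to Hecke. Let $F$ be a number field with adele ring $\A$, let $\pi$ be a cuspidal representation of $\mathrm{PGL}_2(\A)$, and let $\mu$ be a Hecke character. For a factorizable $\varphi\in\pi$, the integral
\[
\int_{F^\times\backslash\A^\times}\varphi\begin{pmatrix}t&0\\0&1\end{pmatrix}\mu(t)\,dt
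\]
is the product of $L(1/2,\pi\otimes\mu)$ and finitely many local factors.

The diagonal torus is the Siegel Levi subgroup of $\mathrm{PGL}_2=\SO_3$, so the integral makes sense in every rank. For a cusp form $\varphi$ on the split group $\SO_{2n+1}$, put
\[
Z(\varphi,\mu)=\int_{\GL_n(F)\backslash\GL_n(\A)}\varphi(m)\mu(\det m)\,dm.
\]
The subgroup $\GL_n$ is spherical \cite{Kra}, and the dual group of the quotient is $\Sp_{2a}(\C)\times\Sp_{2n-2a}(\C)$ with $a=\lceil n/2\rceil$ (see \cite{KS}). The conjectures of Sakellaridis and Venkatesh \cite{SV} therefore predict that only endoscopic forms can have a non-zero period when $n\ge2$. In the framework of Ben-Zvi, Sakellaridis, and Venkatesh \cite{BZSV}, the period should be a sum of $L$-values, with one term for each way of factoring the parameter through the dual group. In particular, one does not expect it to unfold to an Eulerian integral of the Whittaker function.

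Periods which recognize endoscopic forms were found by Gelbart, Rogawski, and Soudry \cite{GeRS} for $\mathrm{U}_3$. For odd orthogonal groups, Ginzburg and Jiang \cite{GJ} conjectured characterizations of this kind and proved a special case. Sums of $L$-values of the predicted shape were obtained by Lu and Xi \cite{LX} for Eisenstein series on general linear groups. Here we compute $Z(\varphi,\mu)$ for all cusp forms, in every rank and over every number field.

\subsection{A formula for Levi periods}

Let $\pi$ be an irreducible cuspidal automorphic representation of $\SO_{2n+1}(\A)$. If $\pi$ is globally generic, then its functorial lift $\Pi$ to $\GL_{2n}(\A)$ is an isobaric sum of distinct cuspidal representations of symplectic type. Let $\cT(\pi)$ be the set of partial sums $\tau$ of degree $2a$, and write $\Pi=\tau\boxplus\tau'$.

\begin{thm}\label{T:intro}
The period $Z(\,\cdot\,,\mu)$ is non-zero on $\pi$ if and only if $\pi$ is globally generic and
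\[
L(1/2,\tau\otimes\mu)\ne0
\]
for some $\tau\in\cT(\pi)$.
\end{thm}

This comes from the identity
\begin{equation}\label{E:intro}
Z(\varphi,\mu)=\sum_{\tau\in\cT(\pi)}c_\tau\cdot L\left(\frac12,\tau\otimes\mu\right)L^\Sigma(1,\tau\times\tau')\prod_{v\in\Sigma}\ell_{\tau,v}(W_v),
\end{equation}
which is stated in full in Theorem \ref{T:main}. Here $\prod_vW_v$ is the Whittaker function of $\varphi$, the data are unramified outside $\Sigma$, and the $\ell_{\tau,v}$ are non-zero local functionals.

\begin{rmk}
For $n\ge2$, the period vanishes whenever $\Pi$ is cuspidal. If $n=2$ and $\Pi=\tau_1\boxplus\tau_2$, then \eqref{E:intro} has two terms, which involve $L(1/2,\tau_1\otimes\mu)$ and $L(1/2,\tau_2\otimes\mu)$.
\end{rmk}

\begin{rmk}
On the dual side, $\cT(\pi)$ is the set of fixed points of the parameter on $\Sp_{2n}/(\Sp_{2a}\times\Sp_{2n-2a})$. The tangent space at such a point gives $\tau\times\tau'$, and the fiber of the tautological bundle of rank $2a$ gives $\tau$. We do not evaluate the constants $c_\tau$, which depend only on $\Sigma$, the measures, and the degrees involved. Nor do we compare the $\ell_{\tau,v}$ with the functionals normalized by the local Plancherel formula in \cite{SV}.
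\end{rmk}

\subsection{An outline of the proof}

One of the groups $G=\SO_{2n+1}$ and $H=\SO_{4a}$ contains the other. Integration over the smaller group pairs $\varphi$ with functions on $H(F)\backslash H(\A)$. The period $Z$ amounts to the pairing with Poincar\'e series attached to $\GL_{2a}\subset H$. We compute this pairing in three steps.
\begin{itemize}
\item These Poincar\'e series need not be square-integrable. We first study those attached to the generalized Shalika subgroup of $H$ introduced by Jiang and Qin \cite{JQ}. We show that they are square-integrable, and that their spectrum is induced from data $\rho_1|\cdot|^{\lambda_1}\otimes\cdots\otimes\rho_r|\cdot|^{\lambda_r}$ whose local exponents fall into pairs with difference $1$.
\item Rankin--Selberg integrals show that $\varphi$ sees only the part of this spectrum where $|\Re\lambda_i|\le1/2$. Together, the two conditions force $|\Re\lambda_i|=1/2$ for all $i$. A limit of spectral multipliers identifies this part with the residual representations attached to the $\tau\in\cT(\pi)$.
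\item A Fourier expansion carries the conclusion over to the Poincar\'e series for $\GL_{2a}$. We determine their residual components from their behavior in the cusps, in terms of the linear periods of Friedberg and Jacquet \cite{FJ}. Comparing three Euler products then gives \eqref{E:intro}.
\end{itemize}
The first step adapts the vanishing arguments of Jacquet and Rallis \cite{JR} and of Ash, Ginzburg, and Rallis \cite{AGR}. It is close in spirit to the work of Lapid and Offen \cite{LO} on the distinguished spectrum of symplectic groups. Multipliers were used to isolate parts of the spectrum in \cite{BLZZ}. We need neither the trace formula nor the Ramanujan conjecture.

\section{Main result}

\subsection{Notation}\label{SS:notation}

Fix a non-trivial character $\psi$ of $F\backslash\A$. For an algebraic group $J$ over $F$, put $[J]=J(F)\backslash J(\A)$. We write $h\cdot\Phi$ for the right translate of a function $\Phi$, and $\beta\cdot\Phi$ for the action of a test function $\beta$. Hecke characters need not be unitary. If $L^\Sigma(s,\cdot)$ has a simple pole at $s=1$, we denote its residue by $L^{\Sigma,*}(1,\cdot)$.

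Let $n\ge1$ and $a=\lceil n/2\rceil$. Let $V$ be the quadratic space with basis $e_{\pm1},\dots,e_{\pm2a}$ and $(e_i,e_{-j})=\delta_{ij}$. Put $H=\SO(V)$, and let $K$ be the standard maximal compact subgroup of $H(\A)$. The Lie algebra of $H$ is $\mathfrak h=\wedge^2V$, where $(u\wedge w)z=(w,z)u-(u,z)w$.

The flag $L_j=\<e_1,\dots,e_j\>$ defines the standard parabolic subgroups $Q=M_QU_Q$. Let $\delta_Q$ be the modulus character, and let $A_Q$ be the usual central complement of $M_Q(\A)^1$, a product of copies of $\R_{>0}$. Let $P$ be the stabilizer of $L_{2a}$. The other standard Siegel parabolic subgroup is $P^\epsilon$, where $\epsilon$ sends $e_{\pm2a}$ to $-e_{\mp2a}$ and fixes the remaining basis vectors.

Put
\[
X=\<e_{2i-1},e_{-2i}\mid1\le i\le a\>,\qquad X^*=\<e_{-(2i-1)},e_{2i}\mid1\le i\le a\>,
\]
and let $R=\GL(X)\subset H$ be the stabilizer of both spaces. We realize $G=\SO_{2n+1}$ as follows.
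\begin{itemize}
\item If $n=2a$, then $G=\SO(V\oplus Fe_0)$ with $e_0$ anisotropic and orthogonal to $V$. Put $G_0=H$.
\item If $n=2a-1$, then $G$ is the stabilizer in $H$ of $e=e_{2a}+e_{-2a}$. Put $G_0=G$.
\end{itemize}
In both cases $M=R\cap G_0\simeq\GL_n$ is a Siegel Levi subgroup of $G$, and
\begin{equation}\label{E:quot}
M\backslash G_0=R\backslash H.
\end{equation}
For odd $n$, this holds because $R$ is transitive on the vectors of norm $(e,e)$. It is valid on rational, local, and adelic points, and on integral points away from $2$.

A function on $[J]$ is called Schwartz if it and all its derivatives decrease rapidly. Such a function remains Schwartz on a subgroup with quasi-affine quotient \cite[Proposition A.1.1]{BP}. This covers reductive subgroups and extensions of semisimple groups by unipotent groups. In particular, $Z(\varphi,\mu)=\int_{[M]}\varphi(m)\mu(\det m)\,dm$ converges absolutely.

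We shall use the following unfolding several times. Suppose that $J$ normalizes a vector group $U$, and consider a period of a Schwartz function over $[J]$ against a character. Fourier expansion along $[U]$ expresses it by absolutely convergent integrals of periods of right translates over $[J_\nu U]$. Here $\nu$ runs over the $J(F)$-orbits of those characters of $[U]$ which agree with the given character on $J\cap U$, and $J_\nu$ is the stabilizer.

\subsection{Measures}

Adelic groups carry their Tamagawa measures. We fix Haar measures on the local groups and on the groups $A_Q$ once and for all. The inner product on $L^2([H])$ is denoted by $\<\ ,\ \>$, and we keep this notation whenever the integral converges.

The symbol $\Sigma$ denotes a finite set of places containing those above $2$ and $\infty$, outside which all data are unramified. We write $\doteq$ for equality up to a non-zero constant depending only on $\Sigma$, on $n$, and on the degrees of the representations involved, the choices above being fixed.

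\subsection{Automorphic representations of $\SO_{2n+1}$}\label{SS:lift}

Let $\pi$ be an irreducible cuspidal automorphic representation of $G(\A)$. Suppose that $\pi$ is globally generic. By \cite{CKPSS} and \cite{GRS01}, it has a functorial lift $\Pi$ to $\GL_{2n}(\A)$. This lift is an isobaric sum of distinct self-dual cuspidal representations of even degree and trivial central character, whose partial exterior square $L$-functions have a pole at $s=1$. We define $\cT(\pi)$ as in the introduction. If $\pi$ is not globally generic, put $\cT(\pi)=\varnothing$.

Local components of unitary cuspidal representations of $\GL_m(\A)$ are induced from tempered representations twisted by exponents in $(-1/2,1/2)$, and these exponents are symmetric about $0$. The same bound holds for the local components of a globally generic $\pi$ \cite[\S10]{CKPSS}.

\subsection{Main result}

\begin{thm}\label{T:main}
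Let $\mu$ be a Hecke character. If $\pi$ is not globally generic, then $Z(\,\cdot\,,\mu)$ vanishes on $\pi$. Suppose that $\pi$ is globally generic. Let $\varphi\in\pi$ have Whittaker function $\prod_vW_v$, where $W_v$ is spherical with $W_v(1)=1$ for $v\notin\Sigma$. Then
\[
Z(\varphi,\mu)=\sum_{\tau\in\cT(\pi)}c_\tau\cdot L\left(\frac12,\tau\otimes\mu\right)L^\Sigma(1,\tau\times\tau')\prod_{v\in\Sigma}\ell_{\tau,v}(W_v).
\]
Here, if $\tau=\tau_1\boxplus\cdots\boxplus\tau_r$ with $\tau_i$ cuspidal,
\begin{itemize}
\item $c_\tau$ is a non-zero constant depending only on $\Sigma$, $n$, and the degrees of the $\tau_i$;
\item $\ell_{\tau,v}$ is a non-zero element of $\Hom_{M(F_v)}(\pi_v,\mu_v^{-1}\circ\det)$, defined in \S\ref{SS:local}, which depends only on $\pi_v$, $\mu_v$, and the $\tau_{i,v}$.
\end{itemize}
Moreover, $Z(\,\cdot\,,\mu)$ vanishes on $\pi$ only if every summand does.
\end{thm}

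Since $\tau$ and $\tau'$ have no common constituent, $L^\Sigma(1,\tau\times\tau')$ is finite and non-zero. Thus Theorem \ref{T:intro} follows.

\section{Eisenstein series}

\subsection{Spectral decomposition}\label{SS:spectral}

We recall what we need of Langlands' theory \cite[II.1--2, III.2, VI.2]{MW95}. There is an orthogonal decomposition $L^2([H])=\bigoplus_\X L^2_\X$ over the classes of cuspidal data $(Q,\rho)$, where we take $\rho$ trivial on $A_Q$. The space $L^2_\X$ is the closed span of the pseudo-Eisenstein series
\[
\theta_\eta=\int_{\Re\lambda=c}E(\eta(\lambda),\lambda)\,\frac{d\lambda}{(2\pi\sqrt{-1})^r}.
\]
Here $(Q,\rho)\in\X$, $r=\dim A_Q$, and $c$ is sufficiently dominant. The function $\eta$ is of Paley--Wiener type, with values in a finite-dimensional space of $K$-finite vectors of the induced representation $I(\rho,\lambda)$. The $\theta_\eta$ are Schwartz functions.

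We say that $\X$ is of \emph{Siegel type} if it has a representative with $Q\subset P$. For such a representative we write $\rho=\rho_1\otimes\cdots\otimes\rho_r$, so that $I(\rho,\lambda)$ is induced from $\bigotimes_i\rho_i|\det|^{\lambda_i}$. Every other representative is of this form, possibly after conjugation by $\epsilon$.

Let $\X$ be of Siegel type. Then $L^2_\X$ is a direct integral of irreducible subquotients of the $I(\rho,\lambda)$, with $\Re\lambda$ bounded. Only finitely many $\lambda$ occur discretely. The remainder is unitarily induced from discrete spectra of proper Levi subgroups, with Lebesgue measure on the twists.

Let $T(\lambda)$ be a real linear combination of exponentials $e^{\<\lambda,y\>}$ with $y\in\R^r$, invariant under signed permutations. Then $\theta_\eta\mapsto\theta_{T\eta}$ extends to a bounded self-adjoint operator $\Delta(T)$, which acts in the direct integral by $T(\lambda)$. The \emph{extremal part} of $L^2_\X$ is the part on which $|\Re\lambda_i|=1/2$ for all $i$.

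\subsection{Residual representations}\label{SS:residual}

Let $\tau=\tau_1\boxplus\cdots\boxplus\tau_r\in\cT(\pi)$. Put
\[
\sigma=\tau_1\otimes\cdots\otimes\tau_r,\qquad\sigma^*=\tau_r\otimes\cdots\otimes\tau_1,\qquad\lambda_0=(1/2,\dots,1/2).
\]
Let $Q,Q^*\subset P$ be the corresponding parabolic subgroups, and let $\X_\tau$ be the class of $(Q,\sigma)$. All blocks have even size, so the representatives of $\X_\tau$ lie in $P$ and correspond to the orderings of the $\tau_i$. We identify each $\tau_i$ with the tensor product of its local Whittaker models by means of the Whittaker coefficient.

By \cite[Theorem 2.1 and its proof]{GRS11}, the function $\prod_i(\lambda_i-1/2)\cdot E(\eta,\lambda)$ is holomorphic at $\lambda_0$. Its value $E^*(\eta)$ there is square-integrable, has $-\lambda_0$ as its only cuspidal exponent, and is non-zero for some $\eta$. Let
\[
\mathcal M_v:I(\sigma_v,\lambda_0)\longrightarrow I(\sigma_v^*,-\lambda_0)
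\]
be the intertwining integral over $U_P(F_v)$. By \S\ref{SS:lift}, its source $\Ind_P^H(\tau_v|\det|^{1/2})$ is a standard module. Hence its image $\mathcal J_v$ is the unique irreducible submodule of the target. Let $\eta=\bigotimes_v\eta_v$ be normalized and spherical outside $\Sigma$. By the Gindikin--Karpelevich formula, the $\sigma^*$-isotypic part of the constant term of $E^*(\eta)$ along $Q^*$ is
\begin{equation}\label{E:GK}
\doteq\frac{\prod_iL^{\Sigma,*}(1,\tau_i,\wedge^2)\prod_{i<j}L^\Sigma(1,\tau_i\times\tau_j)}{L^\Sigma(2,\tau,\wedge^2)}\cdot\bigotimes_{v\in\Sigma}\mathcal M_v\eta_v.
\end{equation}
Here and below we omit the normalized spherical vectors outside $\Sigma$.

Consider the automorphic forms in $L^2_{\X_\tau}$ whose constant term along each parabolic subgroup $Q'$ of the class transforms under $A_{Q'}$ by $\delta_{Q'}^{1/2}|\det|^{-1/2}$. Let $\cE_\tau$ be their closed span, and let $p_\tau$ be the orthogonal projection onto it.

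\begin{lemma}\label{L:residual}
The representation $\cE_\tau$ is irreducible, and its $K$-finite vectors are the $E^*(\eta)$. Taking the $\sigma^*$-isotypic part of the constant term along $Q^*$ identifies the space of these vectors with $\bigotimes_v\mathcal J_v$.
\end{lemma}

\begin{proof}
A form as above is determined by its constant term along $P$. After a twist, this constant term takes values in automorphic forms on $\GL_{2a}$ with cuspidal support $\sigma^*$. By Franke's theorem \cite{Fra}, these are sums of derivatives at $0$ of Eisenstein series induced from $\sigma^*$. As the $\tau_i$ are distinct, such a sum is recovered from the $\sigma^*$-isotypic part of its constant term. Thus our forms embed in $I(\sigma^*,-\lambda_0)$. Their image is semisimple, so it lies in the irreducible module $\bigotimes_v\mathcal J_v$. The $E^*(\eta)$ form a non-zero submodule, and the lemma follows.
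\end{proof}

\section{Automorphic $L$-functions}

\subsection{$L$-functions for $\SO_{2n+1}\times\GL_{2a}$}

For $\varphi\in\pi$ and a function $\Phi$ of moderate growth on $[H]$, put
\[
B(\varphi,\Phi)=\int_{[G_0]}\varphi(g)\Phi(g)\,dg.
\]
When $\Phi$ is an Eisenstein series, these are integrals of Gelbart and Piatetski-Shapiro \cite{GPSR}, Ginzburg \cite{Gin}, and Soudry \cite{Sou93}.

Let $(Q,\rho)$ be a cuspidal datum with $Q\subset P$. For $\eta_v\in I(\rho_v,\lambda)$, let $\eta^W_{v,\lambda}$ be the function on $H(F_v)$ obtained by applying the Jacquet integral on $M_P=\GL_{2a}$. We take its character inverse to the one defining $W_v$. With $N_0$ the standard maximal unipotent subgroup of $G_0$, put
\[
I_v(\lambda;W_v,\eta_v)=\int_{N_0(F_v)\backslash G_0(F_v)}W_v(g)\eta^W_{v,\lambda}(g)\,dg.
\]

\begin{lemma}\label{L:RS}
If $\pi$ is not globally generic, then $B(\varphi,E(\eta,\lambda))=0$. Otherwise, for factorizable data,
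\[
B(\varphi,E(\eta,\lambda))\doteq\cL^\Sigma(\lambda)\prod_{v\in\Sigma}I_v(\lambda;W_v,\eta_v),
\]
where
\[
\cL^\Sigma(\lambda)=\frac{\prod_iL^\Sigma(\frac12+\lambda_i,\Pi\times\rho_i)}{\prod_iL^\Sigma(1+2\lambda_i,\rho_i,\wedge^2)\prod_{i<j}L^\Sigma(1+\lambda_i+\lambda_j,\rho_i\times\rho_j)L^\Sigma(1+\lambda_i-\lambda_j,\rho_i\times\rho_j^\vee)}.
\]
\end{lemma}

\begin{proof}
We recall why the inducing representation of $\GL_{2a}$ need not be cuspidal. The stabilizer of $L_n$ in $G$, taken modulo $\exp(\wedge^2L_n)$, is the mirabolic subgroup of $\GL_{n+1}$. The integral of $\varphi$ over $[\exp(\wedge^2L_n)]$ is cuspidal on this quotient. It therefore equals $\sum_\gamma W(\gamma g)$, where $\gamma$ runs over $\GL_n(F)$ modulo its maximal unipotent subgroup.

The group $G_0$ is transitive on $P\backslash H$. So $B(\varphi,E(\eta,\lambda))$ unfolds to the integral over $N_0(\A)\backslash G_0(\A)$ of $W$ against the Whittaker coefficient of an Eisenstein series on $\GL_{2a}$. The unramified Jacquet integrals give the last factor in the denominator. The other factors come from the Casselman--Shalika formula and Littlewood's identity
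\[
\sum_\nu\chi_\nu(t)s_\nu(z_1,\dots,z_k)=\prod_{i<j}(1-z_iz_j)\prod_i\det(1-z_it)^{-1}\qquad(k\le n+1).
\]
In this identity $\nu$ has at most $n$ parts, $\chi_\nu$ is the irreducible character of $\Sp_{2n}(\C)$, and $s_\nu$ is the Schur polynomial.
\end{proof}

The same evaluation applies to data in $P^\epsilon$. Indeed, $\epsilon$ extends to an element of $G(F)$ if $n$ is even, and centralizes $G$ if $n$ is odd.

\begin{lemma}\label{L:local}
Fix $W_v$ and a $K$-finite $\eta_v$. There is $\varepsilon>0$ such that $I_v(\lambda;W_v,\eta_v)$ converges absolutely and is holomorphic when all $\Re\lambda_i>1/2-\varepsilon$. It has polynomial growth on vertical strips in this region.
\end{lemma}

This is proved in \S\ref{SS:conv-local}. For $\rho=\sigma$, write $I_v(W_v,\eta_v)$ for the value at $\lambda_0$. This bilinear form is non-zero, since the local integrals can be made non-zero at any prescribed point \cite{Sou93}, \cite{Sou95}. Taking residues in Lemma \ref{L:RS}, we get
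\begin{equation}\label{E:RSres}
B(\varphi,E^*(\eta))\doteq\frac{L^\Sigma(1,\tau\times\tau')\prod_iL^{\Sigma,*}(1,\tau_i\times\tau_i)\prod_{i<j}L^\Sigma(1,\tau_i\times\tau_j)}{L^\Sigma(2,\tau,\wedge^2)}\prod_{v\in\Sigma}I_v(W_v,\eta_v).
\end{equation}

\subsection{Linear periods}\label{SS:linear}

Let $\tau_i$ be a cuspidal constituent of $\Pi$, of degree $2b$. For $\phi,\phi'\in\tau_i$, put
\[
(\phi,\phi')=\int_{\R_{>0}\backslash[\GL_{2b}]}\phi(g)\phi'(g)\,dg,\qquad
\Lambda_\mu(\phi)=\int_{\R_{>0}\backslash[\GL_b\times\GL_b]}\phi\begin{pmatrix}g&0\\0&g'\end{pmatrix}\mu\left(\frac{\det g}{\det g'}\right)dg\,dg'.
\]
For factorizable vectors which are normalized and spherical outside $\Sigma$, we have
\begin{align}
(\phi,\phi')&\doteq L^{\Sigma,*}(1,\tau_i\times\tau_i)\prod_{v\in\Sigma}(\phi_v,\phi'_v)_v,\label{E:pet}\\
\Lambda_\mu(\phi)&\doteq L(1/2,\tau_i\otimes\mu)\,L^{\Sigma,*}(1,\tau_i,\wedge^2)\prod_{v\in\Sigma}\Lambda_{\mu_v}(\phi_v).\label{E:lin}
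\end{align}
The first formula is from \cite{JS81}, and $(\ ,\ )_v$ is the usual non-degenerate pairing of Whittaker functions over the mirabolic subgroup.

The second formula combines two results. By \cite[\S8]{JS90}, the Shalika period is $\doteq L^{\Sigma,*}(1,\tau_i,\wedge^2)$ times a product of local Shalika functionals. These are the local exterior square integrals at $s=1$, formed with fixed Schwartz functions of integral $1$. By \cite[\S\S2--3]{FJ}, $\Lambda_\mu$ is the Mellin transform of the Shalika period over $\GL_b(\A)$. The functional $\Lambda_{\mu_v}$ is the local Mellin transform divided by $L(1/2,\tau_{i,v}\otimes\mu_v)$. It is holomorphic in $\mu_v$ and non-zero for every $\mu_v$ (see \cite{FJ}, \cite{AGJ}).

We also recall from \cite[Proposition 2.1]{FJ} and \cite{AGR} that cusp forms on $\GL_{p+q}$ have no period over $\GL_p\times\GL_q$, against any character, when $p\ne q$.

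\section{Proof of Main Theorem}

\subsection{Poincar\'e series}

Let $C$ be a subgroup of $H$ and $\nu$ a character of $[C]$. Denote by $\cC(C,\nu)$ the space of smooth functions $f$ on $H(\A)$ which satisfy $f(ch)=\nu(c)f(h)$ and have compact support modulo $C(\A)$. Put
\[
\Theta_f(h)=\sum_{\gamma\in C(F)\backslash H(F)}f(\gamma h).
\]
We use two pairs $(C,\nu)$. For both of them $\Theta_f$ has moderate growth (see \S\ref{SS:constant}).

The first pair is $(R,\mu\circ\det)$, which we abbreviate to $(R,\mu)$. By \eqref{E:quot},
\begin{equation}\label{E:smoothed}
B(\varphi,\Theta_f)=\int_{M(\A)\backslash G_0(\A)}f(g)Z(g\cdot\varphi,\mu)\,dg\qquad(f\in\cC(R,\mu)).
\end{equation}

For the second pair, let $x=\sum_{i=1}^ae_{2i-1}\wedge e_{-2i}\in\mathfrak h$. Its kernel and image are both $X$, and $\omega(xu,xw)=(xu,w)$ defines a symplectic form on $X$. The centralizer of $x$ is the generalized Shalika subgroup
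\[
S=\Sp(X)\ltimes N,\qquad N=\exp(\wedge^2X).
\]
Let $\psi_S$ be the character of $[S]$ which is trivial on $\Sp(X)$ and sends $\exp(u\wedge w)$ to $\psi(\omega(u,w))$.

\begin{prop}\label{P:shalika}
Let $f\in\cC(S,\psi_S)$.
\begin{enumerate}
\item The function $\Theta_f$ is square-integrable.
\item It is orthogonal to $L^2_\X$ unless $\X$ is of Siegel type.
\item If $\X$ is of Siegel type, then the part of $\Theta_f$ in $L^2_\X$ on which all $|\Re\lambda_i|\le1/2$ is extremal.
\item For $\tau\in\cT(\pi)$, its component in $L^2_{\X_\tau}$ belongs to $\cE_\tau$.
\end{enumerate}
\end{prop}

We prove (1) in \S\ref{SS:L2} and the remaining assertions in \S\ref{S:poincare}.

Let $\varphi\in\pi$, and let $\beta\in C_c^\infty(H(\A))$ be $K$-finite on both sides. Define $\xi=\xi_{\varphi,\beta}$ by
\[
\overline{\xi(h)}=\int_{[G_0]}\varphi(g)\sum_{\gamma\in H(F)}\beta(g^{-1}\gamma h)\,dg.
\]
The kernel has moderate growth, and it vanishes unless $g$ and $h$ have comparable heights in $[H]$. Hence $\xi$ is a $K$-finite Schwartz function, and $\<\Phi,\xi\>=B(\varphi,\beta\cdot\Phi)$.

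\begin{prop}\label{P:extremal}
Let $\X$ be of Siegel type. The component $\xi_\X$ of $\xi$ in $L^2_\X$ is supported where all $|\Re\lambda_i|\le1/2$. Its extremal part is $p_\tau\xi$ if $\X=\X_\tau$ for some $\tau\in\cT(\pi)$, and is zero otherwise.
\end{prop}

This is proved in \S\ref{S:extremal}. The two propositions give
\begin{equation}\label{E:onlyres}
\<\Theta_f,\xi\>=\sum_{\tau\in\cT(\pi)}\<\Theta_f,p_\tau\xi\>,\qquad\<\Theta_f,\theta\>=\<\Theta_f,p_\tau\theta\>
\end{equation}
for $f\in\cC(S,\psi_S)$. Here and below, $\theta$ denotes a finite sum of pseudo-Eisenstein series of class $\X_\tau$.

\subsection{Reduction to the residual spectrum}

For an isotropic subspace $Y\subset V$, let $D_Y\subset H$ be the group which acts on $Y$ with determinant $1$ and trivially on $Y^\perp/Y$. It is the extension of $\SL(Y)$ by the unipotent radical $U_H(Y)$ of the stabilizer of $Y$. We define $U_G(Y)$ in the same way. Call a Schwartz function on $[H]$ \emph{non-degenerate} if all its right translates have integral zero over $[D_Y]$ whenever $\dim Y\ge2$.

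\begin{lemma}\label{L:nondeg}
The functions $\xi$ and $\theta$ are non-degenerate.
\end{lemma}

\begin{proof}
On $\GL(Y)$, the constant term of $\theta$ along $U_H(Y)$ has cuspidal support consisting of some of the $\tau_i$. These have degree at least $2$, so its integral over $[\SL(Y)]$ vanishes.

Suppose that $n$ is even. Then $\bar\xi$ is the restriction to $H$ of a cusp form on $G$. Expand this form along $U_G(Y)/U_H(Y)\simeq Y$. The trivial character gives a constant term. A non-trivial character corresponds to a linear form with kernel $Y_1\ne0$. The product of its stabilizer in $\SL(Y)$ with $U_G(Y)$ contains $U_G(Y_1)$ as a normal subgroup on which the character is trivial. Both contributions vanish by cuspidality.

Suppose that $n$ is odd. The integral unfolds to periods of translates of $\varphi$ over the groups $G\cap D_{Y'}$, where $Y'$ is $H(F)$-conjugate to $Y$. Each of these contains $U_G(Y'\cap e^\perp)$ as a normal subgroup, and $Y'\cap e^\perp\ne0$. Cuspidality applies again.
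\end{proof}

\begin{lemma}\label{L:transfer}
Let $\Phi$ be a non-degenerate Schwartz function. If $\Phi$ is orthogonal to $\Theta_f$ for all $f\in\cC(S,\psi_S)$, then the same holds for all $f\in\cC(R,\mu)$.
\end{lemma}

\begin{proof}
The hypotheses are stable under right translation. It therefore suffices to show that the entire function
\[
\int_{[R]}\overline{\Phi(m)}\mu(\det m)|\det m|^s\,dm
\]
vanishes for $\Re s$ large. Expand $\bar\Phi$ along $[N]$, whose characters are indexed by the alternating forms on $X$. Let $m$ lie in a Siegel set of $R$, with largest diagonal entry $m_1$. The Fourier series at $m$ is absolutely bounded by a fixed power of $\|m\|$ times any negative power of $\max(1,m_1)$. So we may unfold for $\Re s$ large.

The non-degenerate alternating forms make up one $R(F)$-orbit. It contributes an integral of $(S,\psi_S)$-periods of translates of $\bar\Phi$, and these vanish by hypothesis. A degenerate form has a radical $Y$ of dimension at least $2$. The product of its stabilizer with $N$ contains $D_Y$ as a normal subgroup on which all the characters involved are trivial. Hence its contribution vanishes as well.
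\end{proof}

\begin{prop}\label{P:reduction}
Let $f\in\cC(R,\mu)$ be $K$-finite. For each $\tau\in\cT(\pi)$, there is a unique $K$-finite vector $e_\tau(f)\in\cE_\tau$ such that $\<e_\tau(f),\theta\>=\<\Theta_f,\theta\>$ for all $\theta$ of class $\X_\tau$. We have
\[
B(\varphi,\Theta_f)=\sum_{\tau\in\cT(\pi)}B(\varphi,e_\tau(f)).
\]
\end{prop}

\begin{proof}
By \eqref{E:onlyres} and the two lemmas, $\<\Theta_f,\theta\>=0$ whenever $p_\tau\theta=0$. The vectors $p_\tau\theta$ are dense in the admissible representation $\cE_\tau$, so they exhaust its $K$-finite vectors. Since $f$ is $K$-finite, this gives $e_\tau(f)$.

Choose $\theta_\tau$ with $p_\tau\theta_\tau=p_\tau\xi$. By \eqref{E:onlyres}, Lemma \ref{L:transfer} applies to $\xi-\sum_\tau\theta_\tau$. Thus
\[
\<\Theta_f,\xi\>=\sum_\tau\<\Theta_f,\theta_\tau\>=\sum_\tau\<e_\tau(f),\xi\>.
\]
In other words, the continuous function $h\mapsto B(\varphi,h\cdot(\Theta_f-\sum_\tau e_\tau(f)))$ has integral zero against every $\beta$. It is therefore zero.
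\end{proof}

By \eqref{E:smoothed}, this already proves the theorem when $\cT(\pi)$ is empty.

\subsection{Local factors}\label{SS:local}

Fix $\tau\in\cT(\pi)$, and write $Q^*=M^*U^*$. The group $R\cap M^*$ is a product of subgroups $\GL_b\times\GL_b\subset\GL_{2b}$, up to a permutation of the basis. On each of them $\mu\circ\det$ is the character used in \S\ref{SS:linear}. We extend $(\ ,\ )$ and $\Lambda_\mu$ to $\sigma^*$ as products over the blocks.

Let $A(f)\in I(\sigma^*,-\lambda_0)$ be the $\sigma^*$-isotypic part of the constant term of $e_\tau(f)$ along $Q^*$.

\begin{prop}\label{P:constant}
For $h\in H(\A)$ and $\phi\in\sigma^*$, we have
\[
(A(f)(h),\phi)\doteq\int_{(R\cap M^*)(\A)\backslash M^*(\A)}\int_{(R\cap U^*)(\A)\backslash U^*(\A)}f(umh)\,\delta_{Q^*}(m)^{-1/2}|\det m|^{1/2}\Lambda_\mu(m\cdot\phi)\,du\,dm.
\]
\end{prop}

This is proved in \S\ref{SS:constant}. Since $R\cap Q^*$ is a parabolic subgroup of $R$, the set $RQ^*$ is closed and the integrand has compact support.

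For $v\in\Sigma$, define $A_v(f_v)\in I(\sigma_v^*,-\lambda_0)$ by the same formula over $F_v$, using $(\ ,\ )_v$ and $\Lambda_{\mu_v}$. The map $A_v$ is continuous and equivariant. Taking $f_v$ supported near the identity coset shows that it is non-zero.

For $v\notin\Sigma$, take $f_v$ supported on $R(F_v)K_v$ and equal to $1$ on $K_v$. By the Iwasawa decomposition of $R(F_v)$, this support meets $Q^*(F_v)$ in $(R\cap Q^*)(F_v)\cdot(Q^*(F_v)\cap K_v)$. So the places outside $\Sigma$ contribute only a volume. By \eqref{E:pet} and \eqref{E:lin},
\begin{equation}\label{E:A}
A(f)\doteq L(1/2,\tau\otimes\mu)\prod_i\frac{L^{\Sigma,*}(1,\tau_i,\wedge^2)}{L^{\Sigma,*}(1,\tau_i\times\tau_i)}\cdot\bigotimes_{v\in\Sigma}A_v(f_v).
\end{equation}

The global formulas have two local consequences.
\begin{itemize}
\item The image of $A_v$ is $\mathcal J_v$. If $L(1/2,\tau\otimes\mu)\ne0$, then it is contained in $\mathcal J_v$ by \eqref{E:A} and Lemma \ref{L:residual}. The containment extends to all $\mu$ by continuity in the family $\mu|\cdot|^s$. Equality holds because $A_v\ne0$.
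\item The form $I_v(W_v,\eta_v)$ depends only on $W_v$ and $\mathcal M_v\eta_v$. Indeed, if $\mathcal M_v\eta_v=0$, then $E^*(\eta)=0$ by \eqref{E:GK} and Lemma \ref{L:residual}. We may then apply \eqref{E:RSres} with non-zero factors at the other places.
\end{itemize}
Choose $\eta_v$ with $\mathcal M_v\eta_v=A_v(f_v)$. Then $(f_v,W_v)\mapsto I_v(W_v,\eta_v)$ is a well-defined, non-zero, $G_0(F_v)$-invariant bilinear form. For archimedean $v$, it extends continuously to smooth vectors by the Casselman--Wallach theorem. By \eqref{E:quot} and Frobenius reciprocity, there is a unique non-zero continuous $\ell_{\tau,v}\in\Hom_{M(F_v)}(\pi_v,\mu_v^{-1}\circ\det)$ such that
\begin{equation}\label{E:ell}
I_v(W_v,\eta_v)=\int_{M(F_v)\backslash G_0(F_v)}f_v(g)\,\ell_{\tau,v}(g\cdot W_v)\,dg.
\end{equation}
This definition involves only local data.

\subsection{Proof of Theorem \ref{T:main}}

Choose $\eta=\bigotimes_v\eta_v$ as above. By Lemma \ref{L:residual}, $e_\tau(f)$ is $E^*(\eta)$ multiplied by the quotient of the constant in \eqref{E:A} by the constant in \eqref{E:GK}. Substituting this into \eqref{E:RSres}, we obtain
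\[
B(\varphi,e_\tau(f))\doteq L(1/2,\tau\otimes\mu)\,L^\Sigma(1,\tau\times\tau')\prod_{v\in\Sigma}I_v(W_v,\eta_v).
\]
Now combine Proposition \ref{P:reduction} with \eqref{E:smoothed} and \eqref{E:ell}. The two sides of the asserted formula, evaluated at $g\cdot\varphi$ with $g\in\prod_{v\in\Sigma}G_0(F_v)$, have the same integral against every $K$-finite $\bigotimes_{v\in\Sigma}f_v$. They are continuous in $g$, so they agree.

Finally, suppose that $Z(\,\cdot\,,\mu)$ vanishes on $\pi$. Then $\sum_\tau B(\varphi,e_\tau(f))=0$ for all $K$-finite $f$. The maps $e_\tau$ commute with the spherical Hecke algebra of $H$ outside $\Sigma$. This algebra acts on $\cE_\tau$ through the Satake parameters of $\tau|\cdot|^{1/2}\boxplus\tau|\cdot|^{-1/2}$, which determine $\tau$ by \cite{JS81}. Hence each term vanishes separately. This proves the theorem, granted Propositions \ref{P:shalika}, \ref{P:extremal}, and \ref{P:constant} and Lemma \ref{L:local}. \qed

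\section{The spectrum of Poincar\'e series}\label{S:poincare}

\subsection{Constant terms}\label{SS:constant}

Let $C$ be $S$ or $R$. It is the centralizer of an element $y_0\in\mathfrak h(F)$. For $S$ we take $y_0=x$, and for $R$ we take the element acting by $1$ on $X$ and by $-1$ on $X^*$. Let $\cO$ be the $H(F)$-orbit of $y_0$. For $y=\Ad(\gamma^{-1})y_0$, put $C_y=\gamma^{-1}C\gamma$ and $f_y(h)=f(\gamma h)$.

Then $\Theta_f=\sum_{y\in\cO}f_y$. If $f_y(h)\ne0$, then $\Ad(h^{-1})y$ lies in a fixed compact subset of $\mathfrak h(\A)$. Counting rational points shows that $\sum_y|f_y|$ has moderate growth.

Let $Q$ be any standard parabolic subgroup, and let $\Theta_{f,Q}$ be the constant term along it. For $y\in\cO\cap\mathrm{Lie}(M_Q)$, put
\[
\Theta^y_{f,Q}(h)=\sum_{\gamma\in(C_y\cap M_Q)(F)\backslash M_Q(F)}\int_{(C_y\cap U_Q)(\A)\backslash U_Q(\A)}f_y(u\gamma h)\,du.
\]
The character of $C_y$ is trivial on $C_y\cap U_Q$, because $A_Q\subset C_y(\A)$ contracts this group. The function $\Theta^y_{f,Q}$ is the contribution of the $Q(F)$-orbit of $y$ to $\Theta_{f,Q}$, so it has moderate growth.

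Call $Q$ \emph{even} if it is the stabilizer of a flag made of spaces $L_{2k}$. Fix a Siegel set $\fS$. For $c>0$, let $\fS_Q$ be its subset on which every simple root outside $M_Q$ is at least $c$.

\begin{lemma}\label{L:cusp}
If $c$ is large enough in terms of the support of $f$, then the following hold on $\fS_Q$.
\begin{enumerate}
\item If $C=S$, then $\Theta_{f,Q}$ equals $\Theta^x_{f,Q}$ when $Q$ is even, and vanishes otherwise.
\item If $C=R$, then $\Theta_{f,Q}$ is a finite sum of functions $\Theta^y_{f,Q}$. The terms are distinguished by the multiplicities of the eigenvalues of $y$ on the blocks of $M_Q$.
\end{enumerate}
Moreover, for even $Q$, $z\in A_Q$, and every $h\in H(\A)$,
\begin{equation}\label{E:hom}
\Theta^{y_0}_{f,Q}(zh)=\delta_Q(z)^{1/2}|\det z|^{-1/2}\,\Theta^{y_0}_{f,Q}(h),
\end{equation}
where the determinant is taken on the general linear blocks.
\end{lemma}

\begin{proof}
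Let $h\in\fS_Q$ have torus part $t$, and let $u$ lie in a compact fundamental set for $[U_Q]$. If $f_y(uh)\ne0$, then $\Ad(t^{-1})y$ is bounded. The coordinates of $y$ outside $\mathrm{Lie}(Q)$ are rational, and $\Ad(t^{-1})$ expands them by factors $\gg c$. Hence they vanish. So only those $y$ which preserve the flag of $Q$ contribute.

If $C=R$, such a $y$ is semisimple and is therefore $U_Q(F)$-conjugate into $\mathrm{Lie}(M_Q)$. The $R(F)$-orbit of a $y_0$-stable isotropic flag is determined by the dimensions of its intersections with $X$. This proves (2).

Let $C=S$. Call an $x$-stable isotropic space $L$ \emph{free} if $xL=L\cap X$. If $L$ is not free, choose $u\in L\cap X$ outside $xL$, and $w\in X$ with $\omega(xL,w)=0$ and $\omega(u,w)\ne0$. Then $w\in L^\perp$. So $u\wedge w$ spans a subgroup of $S\cap U_H(L)$ on which $\psi_S$ is non-trivial. After conjugation, we conclude that $y$ contributes only if all members of the flag are free for $y$.

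We claim that $S(F)$ is transitive on free isotropic flags of given dimensions. The spaces $xL$ form an $\omega$-isotropic flag in $X$, and $\Sp(X)(F)$ is transitive on such flags. Given this flag, with largest member $Y$, the original flag is determined by a section $Y\to V$ of $x$ with isotropic image. The difference of two such sections extends to a skew map $V/X\to X$, so they are conjugate under $N(F)$. This proves the claim. Free spaces have even dimension and the $L_{2k}$ are free, so (1) follows.

For \eqref{E:hom}, note that $A_Q\subset C(\A)$ and that the character of $C$ is trivial on $A_Q$. Thus $z$ acts by its modulus on $U_Q/(C\cap U_Q)$. As $A_Q$-modules, we have $X^*\simeq X$ and
\[
\mathfrak h\simeq(\wedge^2X)^{\oplus3}\oplus\Sym^2X,\qquad\mathrm{Lie}(C)\simeq\wedge^2X\oplus\Sym^2X.
\]
Let $d$ be the product of the positive weights of $z$ on $\wedge^2X$. The corresponding product for $\Sym^2X$ is $d|\det z|$. So the modulus is $d^2$, while $\delta_Q(z)=d^4|\det z|$.
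\end{proof}

\begin{lemma}\label{L:projection}
Let $(Q,\sigma)$ be any representative of $\X_\tau$. Suppose that the $\sigma$-isotypic part of $\Theta_{f,Q}$ is an exponential polynomial along $A_Q$. Then it equals the $\sigma$-isotypic part of $\Theta^{y_0}_{f,Q}$.
\end{lemma}

\begin{proof}
Fix $h$, and integrate $m\mapsto\Theta_{f,Q}(zmh)$ over $M_Q(F)\backslash M_Q(\A)^1$ against a form in $\sigma$. Let $z$ tend to infinity in a closed subcone of the open positive chamber. Lemma \ref{L:cusp} applies as long as $\|m\|$ is bounded by a small power of $\|z\|$. The other $m$ contribute a rapidly decreasing error, since the cusp form decays.

If $C=R$, each term with $y$ outside the orbit of $y_0$ involves a period over some $\GL_p\times\GL_q$ with $p\ne q$. These terms vanish by \S\ref{SS:linear}. Thus the two isotypic parts differ by an exponential polynomial which decreases rapidly in a cone with non-empty interior. Such a function is zero.
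\end{proof}

\begin{proof}[Proof of Proposition \ref{P:constant}]
By the definition of $e_\tau(f)$, the constant terms of $e_\tau(f)$ and $\Theta_f$ along $Q^*$ have the same $\sigma^*$-isotypic part. Apply Lemma \ref{L:projection} and unfold the sum over $\gamma$ in $\Theta^{y_0}_{f,Q^*}$.
\end{proof}

\subsection{Cuspidal support}

If $\X$ is not of Siegel type, its pseudo-Eisenstein series have zero constant term along $P$. Hence Proposition \ref{P:shalika}(2) follows from the next lemma.

\begin{lemma}
If a Schwartz function $\Phi$ on $[H]$ has zero constant term along $P$, then all its right translates have zero $(S,\psi_S)$-period.
\end{lemma}

\begin{proof}
For $0\le k\le a$, put $V_k=\<e_{\pm j}\mid j>2k\>$, $X_k=X\cap V_k$, and $S_k=S\cap\SO(V_k)$. For $k<a$, let $J_k$ be the stabilizer of $e_{2k+1}$ in $S_k$. Let $U_k$ be the unipotent radical of the stabilizer of $L_1\subset\cdots\subset L_{2k}$. On $[U_k]$ we consider the characters
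\[
u\longmapsto\psi\Bigl(\sum_{i\le2k,\ i<2a}c_i\,(ue_{i+1},e_{-i})\Bigr)\qquad(c_i\in F),
\]
and on $[S_k]$ we use $\psi_S$. We prove the following statements, for all right translates of $\Phi$, by descending induction on $k$.
\begin{itemize}
\item[$(\mathrm A_k)$] The period over $[U_kS_k]$ vanishes for every such character with $c_{2k}=0$.
\item[$(\mathrm B_k)$] For $k<a$, the period over $[U_kJ_k]$ vanishes for every such character.
\end{itemize}
The statement $(\mathrm A_a)$ holds because the characters are trivial on $U_P$. The lemma is $(\mathrm A_0)$.

We first show that $(\mathrm B_k)$ implies $(\mathrm A_k)$. Choose a Schwartz function $\phi$ on $X_k(\A)$ whose symplectic Fourier transform satisfies $\hat\phi(0)-\phi(0)=1$. By Poisson summation,
\[
1=\sum_{0\ne z\in X_k(F)}(\phi-\hat\phi)(g^{-1}z)\qquad(g\in\Sp(X_k)(\A)).
\]
Insert this into the period and unfold. Since $\Sp(X_k)(F)$ is transitive on the non-zero vectors, the result is an integral of periods over $[U_kJ_k]$.

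Next we deduce $(\mathrm B_k)$ from $(\mathrm A_{k+1})$ and $(\mathrm B_{k+1})$. Put $w=e_{2k+1}$ and $w'=e_{2k+2}$. Expand along $U'=\exp(w\wedge w^\perp)\subset\SO(V_k)$, as in \S\ref{SS:notation}. The characters of $[U']$ are $\exp(w\wedge u)\mapsto\psi((z,u))$ with $z\in w^\perp/Fw$. We have
\[
J_k\cap U'=\exp\bigl(w\wedge(X_k+Fw')\bigr),
\]
so the relevant characters are those with $z\in-w'+X_{k+1}$. The subgroup $\exp(e_{-(2k+2)}\wedge X_{k+1})$ of $J_k$ permutes them transitively. The product of $U'$ with the stabilizer of $-w'$ is
\[
U'\cdot\exp(w'\wedge X_{k+1})\cdot S_{k+1}.
\]
Now expand along $\exp(w'\wedge V_{k+1})$, working modulo $U_kU'$. The characters which are trivial on $w'\wedge X_{k+1}$ are indexed by $z\in X_{k+1}$. The orbit $z=0$ gives a period occurring in $(\mathrm A_{k+1})$. If $k+1<a$, there is one more orbit, that of $e_{2k+3}$, and it gives a period occurring in $(\mathrm B_{k+1})$.
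\end{proof}

\subsection{Local exponents}

Let $v$ be a finite place. To an irreducible subquotient of the principal series of $H(F_v)$ induced from unramified characters $\chi_1,\dots,\chi_{2a}$, we attach the multiset $\{\chi_j^{\pm1}\}$.

\begin{lemma}\label{L:pairs}
If the subquotient has a non-zero $(S(F_v),\psi_S^{\pm1})$-equivariant functional, then this multiset is a union of $2a$ pairs of the form $\{\chi,\chi|\cdot|\}$.
\end{lemma}

\begin{proof}
We use induction on $a$, the case $a=0$ being empty. The representation is a quotient of $\Ind_{Q_1}^H(\chi\otimes\varrho)$, where $Q_1$ is the stabilizer of an isotropic line and $\varrho$ is an irreducible representation of $\SO_{4a-2}(F_v)$.

The group $S(F_v)$ has two orbits on isotropic lines $\<w\>$, according to whether $w\in X$ or not. If $w\in X$, then $\psi_S$ is non-trivial on the subgroup $\exp(w\wedge X)$ of the unipotent radical. So this orbit carries no functional.

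For the open orbit take $w=e_2$, so that $xw=e_1$. The stabilizer of $\<w\>$ in $S$ is generated by three groups:
\begin{itemize}
\item the generalized Shalika subgroup $S_1$ of $\SO(V_1)$;
\item the torus acting by a scalar $t$ on $\<w,xw\>$;
\item the unipotent group spanned by $w\wedge xw$ and the elements $xw\wedge u-w\wedge xu$ with $u\in V_1$.
\end{itemize}
The character $\psi_S$ is trivial on the last group, and the torus acts on it with modulus $|t|^{4a-2}$. Its image in $\SO(w^\perp/\<w\>)$ is the whole unipotent radical of the stabilizer of $\<xw\>$.

By Frobenius reciprocity, the normalized Jacquet module of $\varrho$ along this radical has an irreducible subquotient $\chi'\otimes\varrho'$ such that $\varrho'$ has an $(S_1(F_v),\psi_S^{\pm1})$-equivariant functional and
\[
\chi(t)|t|^{2a-1}\cdot\chi'(t)|t|^{2a-2}=|t|^{4a-2}.
\]
Thus $\chi\chi'=|\cdot|$. The multiset consists of the pairs $\{\chi'^{-1},\chi\}$ and $\{\chi^{-1},\chi'\}$, together with the multiset of $\varrho'$.
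\end{proof}

\subsection{Proof of Proposition \ref{P:shalika}(3) and (4)}

Let $\X$ be the class of $(Q,\rho)$, and choose a finite place $v$ at which $\rho$ is unramified. We may assume that $f=f_v\otimes f^v$. The map $f_v\mapsto\Theta_f$ is equivariant, and its source has countable dimension. It is therefore defined pointwise almost everywhere in the direct integral (cf.\ \cite{Ber}). So for almost every constituent in which $\Theta_f$ has a non-zero component, Lemma \ref{L:pairs} applies to the contragredient of the local component at $v$.

Let $d_{ij}$ be the real exponents of $\rho_{i,v}$. The $4a$ numbers $\pm(\Re\lambda_i+d_{ij})$ then form $2a$ pairs with difference $1$. Since the $d_{ij}$ are symmetric about $0$ for each $i$, we get
\[
2a\le2\sum_{i,j}|\Re\lambda_i+d_{ij}|=2\sum_{i,j}\max\{|\Re\lambda_i|,|d_{ij}|\}.
\]
The last sum has $2a$ terms, and $|d_{ij}|<1/2$. If all $|\Re\lambda_i|\le1/2$, it follows that all of them equal $1/2$. This proves (3).

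Now let $\X=\X_\tau$. The $\tau_i$ are distinct. So by the classification of the discrete spectrum of general linear groups \cite{MW89}, each continuous family in $L^2_\X$ is induced from
\[
\tau_{i_1}|\cdot|^{\sqrt{-1}t_1}\otimes\cdots\otimes\tau_{i_k}|\cdot|^{\sqrt{-1}t_k}\otimes\varrho,
\]
with $k\ge1$ and $\varrho$ discrete on a smaller orthogonal group. At $v$, a character in the first block cannot be paired with a character in the same block, as the exponents lie in $(-1/2,1/2)$. Any other pairing confines $(t_1,\dots,t_k)$ to a null set. Hence the component of $\Theta_f$ in $L^2_\X$ is discrete.

Expanding in $K$-types, we may assume that $f$ is $K$-finite. This component is then an automorphic form, so its constant terms are exponential polynomials. By Lemma \ref{L:projection} and \eqref{E:hom}, it belongs to $\cE_\tau$. \qed

\section{Calculation of the extremal part}\label{S:extremal}

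In this section we prove Proposition \ref{P:extremal}. If $\pi$ is not globally generic, then $\xi_\X=0$ by Lemma \ref{L:RS}. So we assume that $\pi$ is globally generic.

\subsection{A contour integral}

Let $\theta_\eta$ be attached to any representative $(Q,\rho)$ of $\X$, and put
\[
\mathcal F(\lambda)=\<E(\eta(\lambda),\lambda),\xi\>=B(\varphi,\beta\cdot E(\eta(\lambda),\lambda)),\qquad
\mathcal G(\lambda)=\mathcal F(\lambda)\prod_i\left(\lambda_i-\frac12\right).
\]
The action of $\beta$ preserves the $K$-finite Paley--Wiener sections. By Lemma \ref{L:RS}, for large enough $\Sigma$, the function $\mathcal F$ is $\cL^\Sigma$ times a finite sum of products of local integrals and Paley--Wiener functions.

Consider the region $\Re\lambda_1\ge\cdots\ge\Re\lambda_r\ge1/2$. The partial Rankin--Selberg $L$-function of two fixed cuspidal representations, normalized as in \S\ref{SS:spectral}, has no zero on $\Re s\ge1$. Its only possible pole there is a simple pole at $s=1$, which occurs when the two are contragredient. After this pole is removed, the function and its derivatives grow polynomially on vertical strips \cite{GS}. Its inverse also grows polynomially on $\Re s\ge1$ \cite{Bru}. The factors of $\cL^\Sigma$ whose arguments have real part at least $2$ are absolutely convergent Euler products.

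Together with Lemma \ref{L:local}, these facts show that $\mathcal G$ is holomorphic near the region. They also show that $\mathcal G$ and its derivatives decrease rapidly on vertical strips within it. In particular, we may shift the contour to get
\begin{equation}\label{E:contour}
\<\Delta(T)\theta_\eta,\xi\>=\int_{\Re\lambda=(c,\dots,c)}T(\lambda)\mathcal F(\lambda)\,\frac{d\lambda}{(2\pi\sqrt{-1})^r}
\end{equation}
for every $c>1/2$.

\subsection{The support}

For $y>0$, take $T_y(\lambda)=\sum_i\cosh(y\lambda_i)$. By \eqref{E:contour},
\[
\<\Delta(T_y)^k\theta_\eta,\xi\>\ll(re^{cy})^k
\]
uniformly in $k\ge0$. So the spectral measure of the pair $(\theta_\eta,\xi)$ for the self-adjoint operator $\Delta(T_y)$ is supported in $[-re^{cy},re^{cy}]$.

The $\theta_\eta$ span a dense subspace, and $c>1/2$ is arbitrary. Thus almost every $\lambda$ in the support of $\xi_\X$ satisfies $|T_y(\lambda)|\le re^{y/2}$ for all rational $y>0$, and hence for all $y>0$. As a function of $y$, $T_y(\lambda)$ is a sum of exponentials with positive coefficients. It follows that $|\Re\lambda_i|\le1/2$ for all $i$.

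\subsection{Proof of Proposition \ref{P:extremal}}

It remains to find the extremal part $\xi^\sharp$ of $\xi_\X$. Put
\[
u_k(\lambda)=\prod_i2e^{-k/2}\cosh(k\lambda_i).
\]
Since $\Delta(u_k)$ is self-adjoint, $u_k$ is real on the spectrum. On the support of $\xi_\X$, the functions $u_k^2=|u_k|^2$ are uniformly bounded, and they converge to the characteristic function of the extremal part. Hence $\xi^\sharp=\lim_k\Delta(u_k^2)\xi_\X$.

Apply \eqref{E:contour} with $T=u_k^2$ and $c=1/2+1/k$. On this contour,
\[
u_k(\lambda)^2=(1+O(e^{-k}))\prod_ie^{2k(\lambda_i-1/2)},
\]
and the integral of $|\mathcal F|$ is $O(k^r)$. So the error term does not affect the limit. The function
\[
g(y)=\int_{\Re\lambda=\lambda_0}\mathcal G(\lambda)e^{\<\lambda-\lambda_0,y\>}\frac{d\lambda}{(2\pi\sqrt{-1})^r}
\]
is a Schwartz function on $\R^r$. Moving its contour to $(c,\dots,c)$ shows that the main term is the integral of $g$ over the set where all $y_i\le2k$. By Fourier inversion,
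\begin{equation}\label{E:limit}
\<\theta_\eta,\xi^\sharp\>=\int_{\R^r}g(y)\,dy=\mathcal G(\lambda_0).
\end{equation}

The value $\mathcal G(\lambda_0)$ vanishes unless every factor in the numerator of $\cL^\Sigma$ has a pole, that is, unless every $\rho_i$ is a constituent of $\Pi$. It also vanishes if $\rho_i=\rho_j$ for some $i<j$, because of the factor $L^\Sigma(1+\lambda_i-\lambda_j,\rho_i\times\rho_j^\vee)^{-1}$. So it can be non-zero only if $\tau=\boxplus_i\rho_i$ belongs to $\cT(\pi)$. In that case all blocks are even. Since $\X$ is of Siegel type, we must have $Q\subset P$ and $\X=\X_\tau$. Thus $\xi^\sharp=0$ for all other classes.

Let $\X=\X_\tau$. The right-hand side of \eqref{E:limit} depends only on $\eta(\lambda_0)$. Therefore the $K$-finite function $\xi^\sharp$ has an infinitesimal character, and its constant terms transform under $A_Q$ by $\delta_Q^{1/2}|\det|^{-1/2}$. So $\xi^\sharp\in\cE_\tau$. Since $\cE_\tau$ is contained in the extremal part, we conclude that $\xi^\sharp=p_\tau\xi$. \qed

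\section{Convergence lemmas}

\subsection{Square-integrability}\label{SS:L2}

We prove Proposition \ref{P:shalika}(1), using only Lemma \ref{L:cusp}. Let $f\in\cC(S,\psi_S)$. For $h\in\fS$, let $t_1,\dots,t_{2a}$ be the absolute values of the coordinates of its torus part $t$. Let $\delta$ be the modulus character of the Borel subgroup. Put
\[
b(h)=\delta(t)^{1/2}t_1^{-1/2},\qquad m_Q(h)=\max\bigl(1,\max_\alpha\alpha(t)\bigr),
\]
where $\alpha$ runs over the simple roots of $M_Q$.

First we show that there is an exponent $d$ such that
\begin{equation}\label{E:crude}
\Theta_{f,Q}(h)\ll b(h)\,m_Q(h)^d\qquad(h\in\fS_Q).
\end{equation}
By Lemma \ref{L:cusp}, we may assume that $Q$ is even and replace $\Theta_{f,Q}$ by $\Theta^x_{f,Q}$. Write $t=zt'$ with $z\in A_Q$ and $t'\in M_Q(\A)^1$. Up to powers of $m_Q(h)$, the element $t'$ is bounded and the entries of $z$ on the general linear blocks are bounded below. In the same sense $|\det z|\gg t_1$. So \eqref{E:crude} follows from \eqref{E:hom} and moderate growth. The exponent $d$ and the set $\fS_Q$ do not change when $f$ is differentiated.

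We now show that $\Theta_{f,Q}\ll b$ on $\fS_Q$, by induction on $Q$ starting from the Borel subgroup. Where $m_Q(h)$ is bounded, this is \eqref{E:crude}. Otherwise $m_Q(h)=\alpha(t)$ is large for some simple root $\alpha$ of $M_Q$. Let $Q'\subset Q$ be obtained by removing $\alpha$, so that $h\in\fS_{Q'}$. The usual integration by parts \cite[I.2.10]{MW95} bounds $\Theta_{f,Q}-\Theta_{f,Q'}$ by any negative power of $\alpha(t)$, times the supremum of finitely many derivatives of $\Theta_{f,Q}$ over unipotent translates of $h$. By \eqref{E:crude}, this difference is $O(b)$. The induction hypothesis bounds $\Theta_{f,Q'}$.

Taking $Q=H$, we obtain $\Theta_f\ll b$ on $\fS$. Every simple root satisfies $1\ll\alpha(t)\ll t_1^2$ on $\fS$, so $b$ is square-integrable there. \qed

\subsection{Local zeta integrals}\label{SS:conv-local}

We prove Lemma \ref{L:local}. Consider a representation of a split group over $F_v$ which is induced from a tempered representation twisted by $\nu$. For a fixed section, any $\varepsilon>0$, and any $d>0$, its Whittaker function satisfies
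\begin{equation}\label{E:whit}
W(t\kappa)\ll\delta(t)^{1/2}\,\|t\|^\varepsilon\max_w|t^{w\Re\nu}|\prod_\alpha(1+|\alpha(t)|)^{-d}.
\end{equation}
Here $\kappa$ lies in the maximal compact subgroup, $w$ runs over the Weyl group, and $\alpha$ runs over the simple roots (cf.\ \cite[Chapter 15]{Wal}).

For general linear groups, the implied constant grows at most polynomially in $\nu$ on vertical strips. At a finite place this follows from periodicity. At an archimedean place, the Jacquet functional is bounded by a fixed Sobolev norm times a polynomial in $\nu$ \cite[\S3]{Jac}. Suppose that all $|\alpha(t)|\le1$. Averaging over a compact part of the unipotent radical, and using a parametrix on the opposite Borel subgroup, we can write $W(t\kappa)$ as a finite sum of matrix coefficients between vectors whose Sobolev norms are polynomially bounded. The standard bound for matrix coefficients of induced representations then gives \eqref{E:whit}. The decay for large $|\alpha(t)|$ follows by differentiating along the simple root subgroups.

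Apply \eqref{E:whit} to $W_v$ and to the Whittaker function on $\GL_{2a}$ which defines $\eta^W_{v,\lambda}$. Let $\vartheta<1/2$ bound the exponents of $\pi_v$ and of the $\rho_{i,v}$. By the Iwasawa decomposition of $G_0$, we must integrate over $t=(t_1,\dots,t_n)\in(F_v^\times)^n$. For either parity of $n$, the modulus characters of the Borel subgroups satisfy
\[
\delta_G(t)^{1/2}\delta_H(t)^{1/2}\delta_{G_0}(t)^{-1}=\prod_j|t_j|^{1/2}.
\]
On the cone $|t_1|\le\cdots\le|t_n|\le1$, the integrand is therefore bounded by a polynomial in $|\lambda|$ times
\[
\prod_j|t_j|^{1/2+\min_i\Re\lambda_i-2\vartheta-\varepsilon},
\]
for any $\varepsilon>0$. Away from this cone, $W_v$ decreases rapidly. Hence the integral converges locally uniformly, with the required growth, when $\min_i\Re\lambda_i>2\vartheta-1/2$. Since $2\vartheta-1/2<1/2$, the lemma follows. \qed

\end{document}
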